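\documentclass[english]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}
\newtheorem{rem}[prop]{Remark}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SpTn}{\Sp_{T(n)}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TP}{\mathrm{TP}}
\newcommand{\BPm}{BP\langle m\rangle}
\newcommand{\too}{\longrightarrow}
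\newcommand{\qin}{\quad\in\quad}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator*{\colim}{colim}

\title{Telescopic Cardinalities via Redshift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that twisted higher semiadditive cardinalities detect the failure of the telescope conjecture, at every prime and every height $n\ge 2$.
Twisting the cardinality of an Eilenberg--MacLane space by a Bockstein class leaves it unchanged $K(n)$-locally, up to $2$-torsion, but changes it $T(n)$-locally by elements of unbounded order.
This gives explicit classes in degree zero that are killed by $K(n)$-localization.
We deduce this from the $K$-theoretic counterexamples to the telescope conjecture by means of a numerical criterion for hyperdescent along a $\ZZ_p$-Galois tower, in terms of the dimensions of its layers.
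\end{abstract}

\section{Introduction}

A Galois extension of fields with a group of order $p$ has dimension $p$.
For commutative ring spectra, the same sentence is far from a tautology.
The dimension of a Galois extension $A\to B$ is an element of $\pi_0(A)$, namely the trace of $1$, and nothing forces it to be an integer.

Chromatic homotopy theory is rich in such generalized numbers.
Fix a prime $p$ and a height $n\ge 1$.
By \cite{HL} and \cite{TeleAmbi}, the $K(n)$-local and $T(n)$-local categories are $\infty$-semiadditive (we write \emph{category} for $\infty$-category).
Hence, if $R$ is a $T(n)$-local commutative ring spectrum and $A$ is a $\pi$-finite space, every map $f\colon A\to\Omega^\infty R$ has an integral
\[
    \int_A f \qin \pi_0(R).
\]
The integral of the constant function $1$ is the \emph{cardinality} $|A|_R$.
Over the Lubin--Tate spectrum $E_n$, cardinalities are completely understood:

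\begin{example}[{\cite{Card}, see also \cite{Ell3,Trans}}]\label{ex-LT}
For a $\pi$-finite $p$-space $A$, the element $|A|_{E_n}$ is the homotopy cardinality of the $n$-fold free loop space of $A$. For instance,
\[
    |B^{n-1}C_{p^j}|_{E_n}=p^j \qin \pi_0(E_n).
\]
\end{example}

Over the spheres $\Sph_{K(n)}$ and $\Sph_{T(n)}$ there is more to see.
At height one, where the two spheres coincide, Carmeli and Yuan found a cardinality which is not an integer:

\begin{example}[{\cite[Theorem A]{CY}}]
For $p=2$, the element $|BC_2|_{\Sph_{K(1)}}-1$ is the non-zero element of order two in $\pi_0(\Sph_{K(1)})$.
\end{example}

At heights $n\ge2$ the two spheres differ, by the disproof of the telescope conjecture due to Burklund, Hahn, Levy and Schlank \cite{BHLS}.
The introduction of \cite{Card} points out how little is known about cardinalities there, especially on the telescopic side.
A basic question is whether they see the difference between the two localizations at all, given that they are defined by the same finite recipe in both.
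We show that they do, once they are allowed to carry a twist.

Recall from \cite{Cyclo} that the $T(n)$-local group algebra $\Sph_{T(n)}[B^nC_{p^c}]$ has a direct factor $\Sph_{T(n)}[\omega_{p^c}]$, the \emph{cyclotomic extension}, which is Galois over the sphere with group $(\ZZ/p^c)^\times$.
It comes with a tautological map
\[
    \omega\colon B^nC_{p^c}\too\Omega^\infty\Sph_{T(n)}[\omega_{p^c}],
\]
which plays the role of a primitive root of unity.
As in Dijkgraaf--Witten theory and in the chromatic Fourier transform \cite{Fourier}, a class $\alpha\in H^n(A;C_{p^c})$ then gives a \emph{twisted cardinality}
\[
    |A|^\alpha:=\int_A\omega\circ\alpha \qin \pi_0(\Sph_{T(n)}[\omega_{p^c}]).
\]
Equivalently, this is one component of the fiberwise cardinality of the map $\alpha\colon A\to B^nC_{p^c}$.
For $c\ge j\ge1$, let $\beta\in H^n(B^{n-1}C_{p^j};C_{p^c})$ be the Bockstein of the extension $C_{p^c}\to C_{p^{c+j}}\to C_{p^j}$, and put
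\[
    \Delta_{c,j}:=|B^{n-1}C_{p^j}|^\beta-|B^{n-1}C_{p^j}| \qin \pi_0(\Sph_{T(n)}[\omega_{p^c}]).
\]
For example, at height two, $\Delta_{c,1}$ measures the effect on the cardinality of $BC_p$ of twisting by the $2$-cocycle that defines $C_{p^{c+1}}$.
Below, the \emph{order} of an element is its additive order, which may be infinite.

\begin{theorem}\label{thm-A}
Let $p$ be any prime and let $n\ge2$.
\begin{enumerate}
    \item For all $c\ge\max(j,2)$, the element $2\Delta_{c,j}$ vanishes in $\pi_0(\Sph_{K(n)}[\omega_{p^c}])$.
    \item There is a constant $C=C(n,p)$ such that, for every $j\ge1$ and all sufficiently large $c$, the order of $\Delta_{c,j}$ in $\pi_0(\Sph_{T(n)}[\omega_{p^c}])$ is at least $p^{(n-1)j}/C$.
    \item Already for $j=1$, the orders of the elements $\Delta_{c,1}$ are unbounded as $c\to\infty$.
\end{enumerate}
\end{theorem}

Since the cyclotomic extension is a direct factor of the group algebra, we get:

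\begin{cor}\label{cor-kernel}
For $n\ge2$ and all sufficiently large $c$, the map
\[
    \pi_0\,L_{T(n)}\Sigma^\infty_+K(\ZZ/p^c,n)\too\pi_0\,L_{K(n)}\Sigma^\infty_+K(\ZZ/p^c,n)
\]
is not injective, and the exponent of its kernel tends to infinity with $c$.
\end{cor}

\begin{rem}
Theorem~\ref{thm-A} uses \cite{BHLS}, and is not a new disproof of the telescope conjecture.
That paper shows that a certain coassembly map in algebraic $K$-theory is not an isomorphism.
Consequences for the size of telescopic homotopy groups and Picard groups have been announced by its authors together with Carmeli and Yanovski.
Our contribution is that the failure is witnessed in degree zero, by classes given by a closed formula.
We are not aware of earlier classes of this kind.
\end{rem}

The link between Theorem~\ref{thm-A} and the opening remark is that, up to a unit, $\Delta_{c,j}$ is the difference between the dimension of $\Sph_{T(n)}[\omega_{p^{c+j}}]$ over $\Sph_{T(n)}[\omega_{p^c}]$ and the number $p^j$.
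We prove a general statement about such dimensions.
By a \emph{$\ZZ_p$-tower} we mean a sequence of $T(n)$-local commutative rings
\[
    R_0\too R_1\too R_2\too\cdots
\]
in which $R_k$ is a $T(n)$-local $\ZZ/p^k$-Galois extension of $R_0$, and the maps are equivariant for the projections $\ZZ/p^{k+1}\to\ZZ/p^k$.
Its $T(n)$-local colimit $R_\infty$ carries an action of $\ZZ$.
We call the tower \emph{complete} if $R_0\to R_\infty^{h\ZZ}$ is an isomorphism, which is the usual condition of hyperdescent along the tower.

\begin{theorem}\label{thm-B}
Let $n\ge2$ and let $R_\bullet$ be a $\ZZ_p$-tower such that $R_\infty$ is $K(n)$-local. The following are equivalent:
\begin{enumerate}
    \item The tower is complete.
    \item For every $k$, the element $\dim_{R_k}(R_{k+1})-p$ of $\pi_0(R_k)$ is killed by $2$.
    \item Some fixed power of $p$ kills $\dim_{R_k}(R_{k+1})-p$ for all sufficiently large $k$.
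\end{enumerate}
\end{theorem}

The hypothesis on $R_\infty$ holds for every tower of $K(n)$-local rings.
For cyclotomic towers, the theorem turns the telescope conjecture for a ring into a statement about its cardinalities:

\begin{cor}\label{cor-tel}
Let $n\ge2$ and let $R$ be a $T(n)$-local commutative ring such that $R[\omega_{p^\infty}]$ is $K(n)$-local.
Then $R$ is $K(n)$-local if and only if the images of the $\Delta_{c,1}$ in $\pi_0(R[\omega_{p^c}])$ have bounded order.
\end{cor}

In \cite{Card}, cardinalities are computed by realizing them as classes of modules in the localized $K$-theory $K_{T(m+1)}:=L_{T(m+1)}K$.
The same can be done here, and it locates the failure of the telescope conjecture in the class of a single dualizable module of rank $p$:

\begin{cor}\label{cor-K}
For every $m\ge1$, the elements
\[
    \bigl[\,\Sph_{K(m)}[\omega_{p^{c+1}}]\,\bigr]-p \qin \pi_0\bigl(K_{T(m+1)}(\Sph_{K(m)}[\omega_{p^c}])\bigr),
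    \qquad c\ge2,
\]
have unbounded orders, while their images in $K(m+1)$-localized $K$-theory are killed by $2$.
\end{cor}

The proof of Theorem~\ref{thm-B} plays two estimates against each other.
Both concern the order of nilpotence, modulo a type $n$ complex, of the Euler class $a$ of the cyclic extension $R_k\to R_{k+j}$.
If the tower is not complete, this order is at least $p^{nj}$ up to a constant, because the $p^j$-series of a formal group of height $n$ begins in degree $p^{nj}$.
On the other hand, if the extension has dimension $p^j$, then $a$ is killed by $p^j$, and a power operation argument shows that its order of nilpotence is at most $p^j$ up to a constant.
The two are incompatible as soon as $n\ge2$.
Each estimate is a computation with a complex orientation, which the rings $R_k$ need not have.
The hypothesis on $R_\infty$ lets us use one anyway, at a bounded cost.

That hypothesis is not available for the sphere, and this is where redshift enters.
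We test the elements $\Delta_{c,j}$ in the algebraic $K$-theory of a ring of height $n-1$.
For the ring considered in \cite{BHLS}, the cyclotomic tower is not complete, and the work of Hahn and Wilson \cite{HW} implies that its colimit is $K(n)$-local.

\begin{rem}
Several of our tools have precedents.
The relation between hyperdescent and uniform exponents of nilpotence is due to Clausen and Mathew \cite{CM}.
The power operation argument is a quantitative form of the proof that torsion is nilpotent in \cite{MNN} and \cite[\S4]{TeleAmbi}.
Proposition~\ref{prop-dim} is closely related to the trace formulas for Thom spectra in \cite{CCRY}, and the proof of Proposition~\ref{prop-BP} follows the argument of Hahn, Raksit and Wilson \cite{HRW} for the Adams summand.
\end{rem}

We end with two things that the method does not give.
The bound on $c$ in Theorem~\ref{thm-A} is not effective.
Also, we do not decide whether an \emph{untwisted} cardinality in $\pi_0(\Sph_{T(n)})$ can fail to be an integer while its $K(n)$-local image is one.
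The natural candidate is $|B^{n-1}C_{p^{c+j}}|$.
Passing to it sums over the Galois conjugates of the twist, which costs a factor of $p^{c-1}$, and our lower bound does not absorb this factor.

\section{The Proof}

Unless stated otherwise, all tensor products, colimits and module categories are $T(n)$-local, and $\one:=\Sph_{T(n)}$.
We fix a finite spectrum $V$ of type $n$ and let $W:=V\otimes DV$ be its endomorphism ring.
The object $W\otimes\one$ is compact in $\SpTn$, and the functor $W\otimes(-)\colon\SpTn\to\Sp$ is conservative and preserves colimits.
A $T(n)$-local spectrum $X$ is $K(n)$-local if and only if $W\otimes X$ is $L_n$-local.
As $L_n$ is smashing, the $K(n)$-local objects form a tensor ideal of $\SpTn$ which is closed under limits and colimits.

We use the following standard facts about a $T(n)$-local Galois extension $A\to B$ with finite group $G$ (see \cite{Rognes,Galois}).
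Since Tate constructions vanish in $\SpTn$, the extension is faithful.
By Galois descent, the functor
\[
    \Psi_{B/A}\colon\Fun(BG,\SpTn)\too\Mod_A,\qquad X\longmapsto(X\otimes B)^{hG},
\]
is symmetric monoidal, preserves colimits, and takes $G_+$ to $B$.
Inflation from a quotient of $G$ corresponds to passing to a subextension, and restriction to a subgroup $H$ corresponds to base change to $B^{hH}$.
Finally, $\dim_A(B)=\tr_{B/A}(1)$, where $\tr_{B/A}\colon B\to B^{hG}=A$ is the transfer.

We begin by interpreting the twisted cardinalities as dimensions.
Recall from \cite{Cyclo} that the augmentation splits $\one[B^nC_p]\simeq\one\times\one[\omega_p]$, that $\one[\omega_{p^c}]$ is the base change of the second factor along $\one[B^nC_p]\to\one[B^nC_{p^c}]$, and that
\[
    \one[B^nC_{p^j}]\simeq\one\times\one[\omega_p]\times\dots\times\one[\omega_{p^j}].
\]
We write $R[\omega_{p^c}]:=R\otimes\one[\omega_{p^c}]$ and $R[\omega_{p^\infty}]:=\colim_cR[\omega_{p^c}]$.
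The \emph{cyclotomic tower} of $R$ is the $\ZZ_p$-tower $R_k=R[\omega_{p^{k+2}}]$.

\begin{prop}\label{prop-dim}
For every $j\ge1$ there is a unit $u_j\in\pi_0(\one)$ such that, for all $c\ge j$,
\[
    u_j\,\Delta_{c,j}=\dim_{\one[\omega_{p^c}]}\bigl(\one[\omega_{p^{c+j}}]\bigr)-p^j \qin \pi_0(\one[\omega_{p^c}]).
\]
\end{prop}

\begin{proof}
Let $G=B^{n-1}C_{p^j}$, and regard $\one$ as a commutative $\one[G]$-algebra through the augmentation.
As a module it is $\one[G]_{hG}$, a $\pi$-finite colimit of invertible modules, so it is dualizable by ambidexterity.
Its dimension $z\in\pi_0(\one[G])$ is the image of $1$ under the trace map $\one\to\one[G]$, which is $\one[G]$-linear.
Hence $z$ lifts to $\pi_0(\one[G]^{hG})$.
The norm map identifies $\one[G]^{hG}$ with $\one[G]_{hG}=\one$, and the resulting map $\one\to\one[G]$ classifies $[G]:=\int_Gg$, the integral of the tautological map $G\to\Omega^\infty\one[G]$.
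Thus
\[
    z=u_j\,[G]\qquad\text{for some }u_j\in\pi_0(\one).
\]

Base change along the augmentation gives $\dim(\one[B^nC_{p^j}])=u_j|G|$.
Over $\one[\omega_{p^c}]$, the algebra $\one[B^nC_{p^j}]$ splits into $p^j$ copies of the unit.
Therefore
\[
    p^j=u_j\,|G| \qin \pi_0(\one[\omega_{p^c}]).
\]
The ring $\one[\omega_{p^c}]$ maps to $E_n$, where $|G|=p^j$ by Example~\ref{ex-LT}.
So $u_j$ maps to $1$ in $\pi_0(E_n)$, and it is a unit because $\one\to E_n$ detects units \cite[\S5.1]{TeleAmbi}.

Now base change along $\omega\circ\beta\colon\one[G]\to\one[\omega_{p^c}]$ instead.
This takes $[G]$ to $|G|^\beta$.
The cofiber sequence of connective spectra
\[
    \Sigma^{n-1}C_{p^j}\xrightarrow{\ \beta\ }\Sigma^nC_{p^c}\too\Sigma^nC_{p^{c+j}}
\]
shows that it takes the algebra $\one$ to
\[
    \one[\omega_{p^c}]\otimes_{\one[B^nC_{p^c}]}\one[B^nC_{p^{c+j}}]\simeq\one[\omega_{p^{c+j}}].
\]
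The dimension of the latter is therefore $u_j|G|^\beta$, and the claim follows by subtracting.
\end{proof}

We now turn to a general $\ZZ_p$-tower $R_\bullet$, and write
\[
    d_{k,j}:=\dim_{R_k}(R_{k+j})-p^j \qin \pi_0(R_k).
\]
The \emph{shift} of the tower by $k$ is the $\ZZ_p$-tower $R_{k+\bullet}$.

\begin{lem}\label{lem-fiber}
Let $F$ be the fiber of $R_0\to R_\infty^{h\ZZ}$.
Then $F\otimes_{R_0}R_\infty=0$.
Moreover, a tower is complete if and only if its shift by $k$ is complete.
\end{lem}

\begin{proof}
Fixed points for $\ZZ$ are a finite limit, so they commute with tensor products and colimits.
By the Galois property,
\[
    R_\infty\otimes_{R_0}R_\infty^{h\ZZ}\simeq\colim_k\Map(\ZZ/p^k,R_\infty)^{h\ZZ}\simeq\colim_kR_\infty^{S^1},
\]
where $\ZZ$ acts by translation and the transition maps are induced by the $p$-fold cover of the circle.
They act on the summand $\Sigma^{-1}R_\infty$ by $p$, so the $T(n)$-local colimit is $R_\infty$.
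This proves the first claim.
Similarly, $R_k\otimes_{R_0}R_\infty^{h\ZZ}\simeq R_\infty^{hp^k\ZZ}$.
So the fiber attached to the shifted tower is $R_k\otimes_{R_0}F$, and the second claim follows since $R_k$ is faithful.
\end{proof}

The easy half of Theorem~\ref{thm-B} says that a complete tower is pulled back from the circle.

\begin{prop}\label{prop-complete}
If $R_\bullet$ is complete, then $2d_{k,j}=0$ for all $k$ and $j$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem-fiber} we may assume that $k=0$.
The symmetric monoidal functor $\Mod_{R_0}\to(\Mod_{R_\infty})^{h\ZZ}$ is an isomorphism on endomorphisms of the unit, by completeness.
It takes $R_j$ to the image of the permutation representation $\Sph^{\ZZ/p^j}\in\Fun(B\ZZ,\Sp)$.
The dimension of that representation lies in $\pi_0(\Sph^{S^1})\simeq\ZZ\oplus\ZZ/2$, and its first component is $p^j$.
\end{proof}

For the other half we measure nilpotence.
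Given a commutative algebra $A$, a map $x$ of $A$-modules and an $A$-module $Y$, let
\[
    \nu(x;Y):=\inf\{\,r\ge0\mid x^{\otimes r}\otimes_AY\text{ is null as a map of $A$-modules}\,\}.
\]
This number does not increase if $Y$ is replaced by a retract or is tensored with another module.
If $x$ factors through a map $h$, then $\nu(x;Y)\le\nu(h;Y)$.

\begin{lem}\label{lem-exp}
\begin{enumerate}
    \item For a cofiber sequence $Y'\to Y\to Y''$, we have $\nu(x;Y)\le\nu(x;Y')+\nu(x;Y'')$.
    \item For a map $y\colon A\to\lambda$ with $\nu(y;Y)<\infty$, we have
    \[
        \nu(x;Y)\le\nu(y;Y)\cdot\nu(x;Y\otimes_A\fib(y)).
    \]
\end{enumerate}
\end{lem}

\begin{proof}
If $x^{\otimes s}\otimes Y''$ is null, then $x^{\otimes s}\otimes Y$ lifts through $Y'$.
If also $x^{\otimes r}\otimes Y'$ is null, it follows that $x^{\otimes(r+s)}\otimes Y$ is null.
This proves (1).
For (2), if $y^{\otimes r}\otimes Y$ is null, then $Y$ is a retract of $Y\otimes\fib(y^{\otimes r})$.
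The latter has a filtration with the $r$ subquotients $Y\otimes\fib(y)\otimes\lambda^{\otimes i}$ for $0\le i<r$, so we conclude by (1).
\end{proof}

Let $L$ be the standard character of $S^1$, and regard $\ZZ/p^j$ as the subgroup of $S^1$ of order $p^j$.
The \emph{Euler class} of the extension $R_k\to R_{k+j}$ is the map of $R_k$-modules
\[
    a_{k,j}:=\Psi_{R_{k+j}/R_k}(S^0\to S^L).
\]
We abbreviate $a_k:=a_{0,k}$ and $\nu_k:=\nu(a_k;W\otimes R_0)$.
By the compatibilities of $\Psi$, the base change of $a_{k+j}$ to $R_k$ is $a_{k,j}$, and
\[
    a_k=\Psi_{R_{k+j}/R_0}\bigl(S^0\to S^{L^{p^j}}\bigr).
\]

\begin{lem}\label{lem-nu}
\begin{enumerate}
    \item The numbers $\nu_k$ are finite and non-decreasing.
    \item For every map $x$ of $R_0$-modules, $\nu(x;W\otimes R_0)\le2\nu_k\cdot\nu(x;W\otimes R_k)$.
    \item If the tower is not complete, then $\nu_k\to\infty$.
\end{enumerate}
\end{lem}

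\begin{proof}
(1) The map $S^0\to S^L$ is null on underlying spectra, so $\colim_rS^{rL}$ vanishes in $\Fun(B\ZZ/p^k,\SpTn)$.
Since $\Psi$ preserves colimits and $W\otimes R_0$ is compact, $\nu_k$ is finite.
The $p$-th power map $S^L\to S^{L^p}$ shows that $a_k$ factors through $a_{k+1}$, so $\nu_k\le\nu_{k+1}$.

(2) The fiber of $a_k$ is the image under $\Psi$ of the unit circle $S(L)_+$.
This is a free $\ZZ/p^k$-complex with two cells, so $\fib(a_k)$ is an extension of $R_k$ and $\Sigma R_k$.
Now apply Lemma~\ref{lem-exp}.

(3) Suppose that $2\nu_k\le r$ for all $k$.
Let $\iota_k\colon J_k\to R_0$ be the fiber of $R_0\to R_k$, for $k\le\infty$.
The map $\iota_k\otimes_{R_0}R_k$ is null, so by (2) the map $\iota_k^{\otimes r}\otimes W$ is null for all finite $k$.
By Lemma~\ref{lem-fiber}, $\iota_\infty\otimes_{R_0}F$ is an isomorphism.
Hence so is
\[
    \colim_k\ W\otimes J_k^{\otimes r}\otimes_{R_0}F\too W\otimes F.
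\]
This colimit is computed in spectra, and each of its terms maps to $W\otimes F$ by a null map.
So $W\otimes F=0$, and the tower is complete.
\end{proof}

The next lemma is the only place where the hypothesis on $R_\infty$ is used.
It says that, far enough up the tower, a relation that holds in Morava $K$-theory holds after taking a bounded power.
By the smash product theorem of Hopkins and Ravenel, $L_{K(n)}W$ lies in the thick subcategory generated by the $K(n)$-modules \cite[\S8]{HS}.
We fix $M\ge1$ such that it is a retract of a spectrum with a filtration of length $M$ whose subquotients are $K(n)$-modules.
This number does not depend on the tower.

\begin{lem}\label{lem-deep}
Assume that $R_\infty$ is $K(n)$-local.
Let $h\colon Z\to Z'$ be a map in $\Fun(BG,\SpTn)$, where either $G$ is finite and $Z$ is dualizable, or $G=S^1$ and $Z$ is a finite free $G$-complex.
Suppose that the composite $Z\to Z'\to K(n)\otimes Z'$ is null.
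Then for all sufficiently large $k$, and every colimit preserving symmetric monoidal functor $\Phi\colon\Fun(BG,\SpTn)\to\Mod_{R_k}$, we have
\[
    \nu(\Phi(h);W\otimes R_k)\le M.
\]
\end{lem}

\begin{proof}
Let $H$ be the spectrum of equivariant maps from $Z$ to $Z'$.
The spectrum of equivariant maps from $Z$ to $K(n)\otimes Z'$ is $K(n)\otimes H$.
In the first case this holds by Tate vanishing, and in the second because only a finite limit is involved.
So $h\in\pi_0(H)$ vanishes in $\pi_0(K(n)\otimes H)$.
Writing $K(n)$ as a filtered colimit of finite spectra, we find a factorization $\Sph\to U\to K(n)$ of the unit, with $U$ finite, such that $h$ vanishes in $\pi_0(U\otimes H)$.
Let $f\colon D\to\Sph$ be the fiber of $\Sph\to U$.
Then $K(n)_*(f)=0$, and $h$ factors equivariantly through $f\otimes Z'$.

Since $K(n)$ is a field, $f$ becomes null after tensoring with any $K(n)$-module.
By the argument of Lemma~\ref{lem-exp}(1), the map $f^{\otimes M}\otimes L_{K(n)}W$ is null.
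The unit of the $K(n)$-local ring $W\otimes R_\infty$ factors through $L_{K(n)}W$, so the composite
\[
    D^{\otimes M}\too\Sph\too W\otimes R_\infty\simeq\colim_kW\otimes R_k
\]
is null.
As $D$ is finite, the composite into $W\otimes R_k$ is already null for all large $k$.
For such $k$, the map $f^{\otimes M}\otimes W\otimes R_k$ is a null map of $R_k$-modules, because $W\otimes R_k$ is an $R_k$-algebra.
Finally, $\Phi(h)$ factors through $f\otimes\Phi(Z')$.
\end{proof}

We can now prove the two estimates. The first is the lower bound.

\begin{prop}\label{prop-lower}
Assume that $R_\infty$ is $K(n)$-local and that the tower is not complete.
Then for every $j$ and all sufficiently large $k$,
\[
    \nu(a_{k,j};W\otimes R_k)\ge\frac{p^{nj}}{4M}.
\]
\end{prop}

\begin{proof}
Put $Q=p^{nj}$, and let $S$ be the unit sphere of $L^{\oplus Q}$.
It is a finite free $S^1$-complex with quotient $\CC P^{Q-1}$.
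Consider the $S^1$-equivariant map
\[
    h\colon S_+\too S^0\too S^{L^{p^j}}.
\]
Under the Thom isomorphism, its image in Morava $K$-theory is the class
\[
    [p^j](t) \qin K(n)^*(\CC P^{Q-1})\simeq K(n)^*[t]/(t^Q),
\]
which is zero since the formal group has height $n$.
So Lemma~\ref{lem-deep} applies to $h$.
After shifting the tower, which keeps it incomplete, we may assume that the conclusion of that lemma holds over $R_0$.

For any $k$, let $\Phi$ be restriction to $\ZZ/p^{k+j}$ followed by $\Psi_{R_{k+j}/R_0}$.
Then $\Phi(S_+)=\fib(a_{k+j}^{\otimes Q})$, and $\Phi(h)$ is the composite of $\Phi(S_+)\to R_0$ with $a_k$.
Using the diagonal $S\to S^{\times(M+1)}$, the map $a_k^{\otimes M}\otimes\Phi(S_+)$ factors through $\Phi(h)^{\otimes M}\otimes\Phi(S_+)$.
Hence $\nu(a_k;W\otimes\Phi(S_+))\le M$, and Lemma~\ref{lem-exp}(2) with $y=a_{k+j}^{\otimes Q}$ gives
\[
    \nu_k\le M\left\lceil\frac{\nu_{k+j}}{Q}\right\rceil.
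\]
On the other hand, put $N_k=\nu(a_{k,j};W\otimes R_k)$.
Lemma~\ref{lem-nu}(2) with $x=a_{k+j}$ gives $\nu_{k+j}\le2\nu_kN_k$.
Together,
\[
    \nu_k\le\frac{2MN_k}{Q}\,\nu_k+M.
\]
By Lemma~\ref{lem-nu}, for all large $k$ we have $2M\le\nu_k<\infty$, and then $N_k\ge Q/4M$.
\end{proof}

The upper bound rests on the following consequence of semiadditivity.
Note that the exponent in it does not depend on the height.

\begin{lem}\label{lem-delta}
Let $B$ be a $T(n)$-local commutative ring and let $x\in\pi_0(B)$.
If $p^rx=0$, then $x^{p^r}$ is divisible by $p$.
\end{lem}

\begin{proof}
By \cite[Theorem 4.3.2]{TeleAmbi}, the ring $\pi_0(B)$ has an operation $\delta$ with $\delta(0)=0$ and
\[
    \delta(x+y)=\delta(x)+\delta(y)+\frac{x^p+y^p-(x+y)^p}{p}.
\]
By induction, $\delta(sx)=s\delta(x)+\frac{s-s^p}{p}x^p$ for every $s\ge0$.
The lemma is trivial for $r=0$.
For $r\ge1$, taking $s=p^r$ shows that $p^{r-1}$ kills the element
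\[
    x_1:=(1-p^{r(p-1)})x^p+p\delta(x).
\]
By induction on $r$, the element $x_1^{p^{r-1}}$ is divisible by $p$, and $x_1\equiv x^p$ modulo $p$.
\end{proof}

\begin{prop}\label{prop-upper}
Assume that $R_\infty$ is $K(n)$-local, and fix $j$ and $b$.
For all sufficiently large $k$, if $p^bd_{k,j}=0$, then
\[
    \nu(a_{k,j};W\otimes R_k)\le Mp^{b+j}.
\]
\end{prop}

\begin{proof}
Put $G=\ZZ/p^j$ and $N=p^{b+j}$.
In $\Fun(BG,\SpTn)$, consider the canonical map
\[
    g\colon(S^L)^{\otimes N}\too\bigl((S^L)^{\otimes N}\bigr)_{h\Sigma_N}/p,
\]
and let $h\colon Z\to(S^L)^{\otimes N}$ be its fiber.
The object $Z$ is dualizable by ambidexterity.
Apply the Thom isomorphism to the representation $L\otimes\CC^N$ of $G\times\Sigma_N$.
It identifies $K(n)\otimes g$, equivariantly for the trivial action of $G$ on both sides, with the inclusion of the base point
\[
    \Sigma^{2N}K(n)\too\Sigma^{2N}K(n)\otimes(B\Sigma_N)_+/p.
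\]
This map has a retraction, as $p=0$ in $K(n)$.
Hence $K(n)\otimes h$ is null, and Lemma~\ref{lem-deep} applies to $h$.

Let $k$ be large enough for the conclusion of that lemma, and assume that $p^bd_{k,j}=0$.
Write $\Psi=\Psi_{R_{k+j}/R_k}$ and $\lambda=\Psi(S^L)$, and regard $a=a_{k,j}$ as an element of $\pi_0(\lambda)$.
The dimension of $G_+$ is the composite $S^0\to G_+\to S^0$, and $G_+\to S^0\to S^L$ is null.
So $\dim_{R_k}(R_{k+j})\cdot a=0$, and our assumption gives $p^{b+j}a=0$.

Now apply Lemma~\ref{lem-delta} to $a$, as an element of the free commutative $R_k$-algebra on $\lambda$.
Projecting to the summand $(\lambda^{\otimes N})_{h\Sigma_N}$ of that algebra, we find that the image of $a^{\otimes N}$ there is divisible by $p$.
Since $\Psi$ is symmetric monoidal and preserves colimits, this says that $\Psi(g)\circ a^{\otimes N}=0$.
So $a^{\otimes N}$ factors through $\Psi(h)$, and $a^{\otimes NM}$ vanishes on $W\otimes R_k$.
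\end{proof}

Comparing the two estimates gives a quantitative form of the criterion.

\begin{prop}\label{prop-order}
Assume that $R_\infty$ is $K(n)$-local and that the tower is not complete.
Then for every $j$ and all sufficiently large $k$, the order of $d_{k,j}$ is at least $p^{(n-1)j}/4M^2$.
\end{prop}

\begin{proof}
There are finitely many $b\ge0$ with $p^b<p^{(n-1)j}/4M^2$.
Take $k$ large enough for Proposition~\ref{prop-lower}, and for Proposition~\ref{prop-upper} with each of these $b$.
If one such $p^b$ killed $d_{k,j}$, we would get $p^{nj}/4M\le Mp^{b+j}$, which is false.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-B}]
Proposition~\ref{prop-complete} shows that (1) implies (2), and (2) clearly implies (3).
Assume that $p^bd_{k,1}=0$ for all large $k$.
Transitivity of transfers gives
\[
    d_{k,j+1}=p\,d_{k,j}+\tr_{R_{k+j}/R_k}(d_{k+j,1}).
\]
Hence $p^bd_{k,j}=0$ for all large $k$ and all $j$.
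If the tower were not complete, Proposition~\ref{prop-order} would give $p^b\ge p^{(n-1)j}/4M^2$ for all $j$.
This is impossible for $n\ge2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-tel}]
By Proposition~\ref{prop-dim} and Theorem~\ref{thm-B}, it suffices to show that $R$ is $K(n)$-local if and only if its cyclotomic tower is complete.
The cyclotomic tower of a $K(n)$-local ring is complete (see \cite[\S1.4]{Desc}).
Indeed, this can be checked after tensoring with $E_n$, over which the tower splits.
Conversely, if the tower is complete, then $R[\omega_{p^2}]\simeq R[\omega_{p^\infty}]^{h\ZZ}$ is $K(n)$-local.
Hence so is $R$, which is its homotopy fixed points for a finite group.
\end{proof}

It remains to find a ring to which the criterion applies non-trivially.
Put $m=n-1\ge1$, and let $\BPm$ be the $\mathbb{E}_3$-$MU$-algebra form of the truncated Brown--Peterson spectrum of \cite{HW} which is used in \cite{BHLS}.

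\begin{prop}\label{prop-BP}
The spectrum $K_{T(n)}(\BPm)$ is $K(n)$-local.
\end{prop}

\begin{proof}
In this proof, tensor products are taken in spectra, and $B=\BPm$.
By \cite[Corollary~E]{LMMT}, the cyclotomic trace $K(B)\to\TC(B)$ is a $T(n)$-equivalence, as $n\ge2$ and $B$ is connective.
Since $B$ is $T(n)$-acyclic, so is $\THH(B)_{hS^1}$, and thus $\TC^-(B)\to\TP(B)$ is a $T(n)$-equivalence.
It therefore suffices to show that $L_{T(n)}\TC^-(B)$ is $K(n)$-local.

Descent along $\THH(MU)\to MU$ presents $\THH(B)$ as the totalization of the cosimplicial spectrum with $S^1$-action
\[
    X^\bullet=\THH(B/MU^{\otimes(\bullet+1)}).
\]
We use two facts from \cite[\S2.5 and \S6.1]{HW}.
Each $\pi_*(X^s)$ is a free $\pi_*(B)$-module on generators of even degree.
The cohomology of the cosimplicial group $\pi_*(X^\bullet)/(p,v_1,\dots,v_m)$ is
\[
    \FF_p[\mu]\otimes\Lambda(\lambda_1,\dots,\lambda_{m+1}),
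\]
with $\mu$ in cohomological degree $0$ and each $\lambda_i$ in cohomological degree $1$.
In particular, it vanishes in cohomological degrees above $m+1$.

Choose a generalized Moore spectrum $V'=\Sph/(p^{i_0},\dots,v_m^{i_m})$ with a $v_n$-self map $v$.
Then $\pi_*(V'\otimes X^\bullet)$ is even, and has a finite filtration by shifts of $\pi_*(X^\bullet)/(p,\dots,v_m)$.
So its cohomology also vanishes above degree $m+1$.
Let $Y^\bullet=V'\otimes(X^\bullet)^{hS^1}$.
By evenness, $\pi_*(Y^\bullet)$ has a complete filtration whose subquotients are shifts of $\pi_*(V'\otimes X^\bullet)$, and its cohomology vanishes in the same range.
The Bousfield--Kan spectral sequences of $Y^\bullet$ and of $v^{-1}Y^\bullet$ thus have a horizontal vanishing line on the second page.
Comparing them gives
\[
    v^{-1}V'\otimes\TC^-(B)\simeq v^{-1}\Tot(Y^\bullet)\simeq\Tot(v^{-1}Y^\bullet).
\]
Each $(X^s)^{hS^1}$ is an $MU$-module, and the telescope conjecture holds for $MU$-modules.
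So each $v^{-1}Y^s$ is $K(n)$-local, and hence so is the totalization.
The left hand side is $V'\otimes L_{T(n)}\TC^-(B)$, which proves the claim.
\end{proof}

We use the following form of the main result of \cite{BHLS} (see Theorems~A, 5.4 and~6.25 there).
There is an action of $\ZZ$ on the associative ring $\BPm$, by an Adams operation, with these properties:
\begin{enumerate}
    \item[(i)] For some $k$, the ring $L_{T(m)}\BPm$ with its action of $p^k\ZZ$ is isomorphic to a $K(m)$-local commutative ring with an action by commutative ring maps, namely a homotopy fixed point spectrum of $E_m$.
    \item[(ii)] For every $k$, the source of the coassembly map
    \[
        K_{T(n)}(\BPm^{hp^k\ZZ})\too K_{T(n)}(\BPm)^{hp^k\ZZ}
    \]
    is not $K(n)$-local, and the map becomes an isomorphism after cyclotomic completion, that is, after tensoring with $\one[\omega_{p^\infty}]$.
\end{enumerate}

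\begin{prop}\label{prop-test}
There is a $K(m)$-local commutative ring $A$ such that $R=K_{T(n)}(A)$ is not $K(n)$-local, while $R[\omega_{p^\infty}]$ is $K(n)$-local.
\end{prop}

\begin{proof}
Take $k$ as in (i), and let $A$ be the commutative ring $(L_{T(m)}\BPm)^{hp^k\ZZ}$.
The map $\BPm^{hp^k\ZZ}\to A$ is a $T(m)$-equivalence between $T(n)$-acyclic rings.
By the purity theorem \cite{LMMT,CMNN}, it induces an isomorphism on $K_{T(n)}$.
So by (ii), $R$ is not $K(n)$-local, and
\[
    R[\omega_{p^\infty}]\simeq K_{T(n)}(\BPm)^{hp^k\ZZ}\otimes\one[\omega_{p^\infty}].
\]
The right hand side is $K(n)$-local by Proposition~\ref{prop-BP}.
\end{proof}

We are now ready to prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm-A}]
By Proposition~\ref{prop-dim}, the image of $\Delta_{c,j}$ over any $T(n)$-local commutative ring is a unit multiple of the element $d_{c-2,j}$ of its cyclotomic tower.
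The cyclotomic tower of $\Sph_{K(n)}$ is complete, so (1) follows from Proposition~\ref{prop-complete}.

Now let $R$ be the ring of Proposition~\ref{prop-test}.
Its cyclotomic tower has a $K(n)$-local colimit, and is not complete, as we saw in the proof of Corollary~\ref{cor-tel}.
The order of $\Delta_{c,j}$ is at least the order of its image in $\pi_0(R[\omega_{p^c}])$.
So (2) follows from Proposition~\ref{prop-order}, with $C=4M^2$, and (3) follows from Theorem~\ref{thm-B}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-K}]
Let $n=m+1$, and let $A$ be any $K(m)$-local commutative ring.
Cyclotomic redshift \cite[\S1.3]{Desc} gives equivariant isomorphisms of rings
\[
    K_{T(n)}(A[\omega_{p^c}])\simeq K_{T(n)}(A)[\omega_{p^c}].
\]
By Galois descent for $p$-groups, the transfer from level $c+1$ to level $c\ge2$ is induced by restriction of scalars on dualizable modules \cite[\S2 and Corollary 4.16]{CMNN}.
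It thus takes $1$ to the class of the module $A[\omega_{p^{c+1}}]$.
In other words, $[A[\omega_{p^{c+1}}]]-p$ is the element $d_{c-2,1}$ of the cyclotomic tower of $K_{T(n)}(A)$.

After $K(n)$-localization, this element is killed by $2$, by Proposition~\ref{prop-complete}.
For the ring $A$ of Proposition~\ref{prop-test}, these elements have unbounded orders by Theorem~\ref{thm-B}.
They are the images of the corresponding elements for $\Sph_{K(m)}$, which therefore have unbounded orders as well.
\end{proof}

\end{document}
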